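# A partition relation without strongly compact cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** If $\theta$ is infinite and $\lambda>2^{2^\theta}$ is regular, then $(2^{<\lambda})^+\to(\lambda+k)^2_\theta$ for every $k<\omega$. It is not possible in ZFC to replace $k$ by $\omega$, or to allow $\lambda=2^{2^\theta}$. The relation $\omega_3\to(\omega_2+2)^2_\omega$ is independent of GCH, relative to a measurable cardinal.

## §1

We determine how much of Shelah's theorem [Sh761] survives, for regular $\lambda$, without its strongly compact cardinal.

**1.1 Theorem.** *If $\theta$ is an infinite cardinal and $\lambda>2^{2^\theta}$ is regular, then $(2^{<\lambda})^+\to(\lambda+k)^2_\theta$ for every $k<\omega$.*

**1.2 Theorem.** *Let $\lambda=\lambda^{<\lambda}$ be uncountable. Each of the following holds in some forcing extension that preserves cardinals, adds no sequence of ordinals of length $<\lambda$, and preserves GCH if GCH holds:*

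1. $\lambda^+\not\to(\lambda+\omega)^2_\omega$;
2. $\lambda^+\not\to(\lambda+2)^2_\theta$, *provided that $\theta$ is an infinite regular cardinal and $\lambda\in\{\theta^+,\theta^{++}\}$.*

**1.3 Theorem.** *Let $\lambda$ be regular, and let $I$ be a proper countably complete ideal on $\lambda$ containing the bounded sets. If the forcing $\mathcal P(\lambda)/I$ has a $\sigma$-closed dense subset, then $(2^{<\lambda})^+\to(\lambda+k)^2_\omega$ for every $k<\omega$.*

**1.4 Corollary.** (1) *Assume GCH. Let $\theta<\lambda$ be infinite regular cardinals and let $\zeta\ge2$. If $\zeta<\omega$ and $\lambda>\theta^{++}$, then $\lambda^+\to(\lambda+\zeta)^2_\theta$. In every other case this relation fails in an extension preserving cardinals and GCH.*

(2) *GCH implies $\omega_4\to(\omega_3+k)^2_\omega$ for all $k<\omega$, but does not imply $\omega_3\to(\omega_2+2)^2_\omega$. The latter relation is consistent with GCH if a measurable cardinal is consistent.*

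The subject begins with the Erdős–Rado theorem [ER], which gives $(2^{<\lambda})^+\to(\lambda+1)^2_\theta$ for regular $\lambda>\theta$. Longer homogeneous sets were found for two colours by Hajnal (unpublished) and by Shelah [Sh26]. Baumgartner, Hajnal and Todorčević [BHT] obtained $\lambda+\zeta$ for finitely many colours when $2^{|\zeta|}<\lambda$. The first open problem listed in [BHT], which goes back to Erdős and Hajnal [EH71], is whether GCH implies $\omega_3\to(\omega_2+2)^2_\omega$. For infinitely many colours, Shelah [Sh761] obtained $\lambda+\zeta$ when $\zeta,\theta<\kappa<\lambda$ and $\kappa$ is strongly compact.

Theorem 1.1 contains the case of finite $\zeta$ of that result. By Theorem 1.2(1), the case of infinite $\zeta$ is not provable in ZFC. Even a measurable $\kappa$ would not suffice, since the forcing preserves measurable cardinals below $\lambda$. We do not treat singular $\lambda$, and we leave open the case $\lambda=\theta^{++}$ with $\theta$ singular.

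**Notation.** Arguments of colourings are listed in increasing order. A set is *$n$-homogeneous* if all its pairs have colour $n$. For sets of ordinals, $u<v$ means that every element of $u$ is below every element of $v$. The cardinal $\chi$ is regular and large enough.

Both positive theorems go through the following statement about $\lambda$ itself.

$(*)_{\lambda,\theta}$: For every $c:[\lambda]^4\to\theta$ and $1\le k<\omega$ there are $n<\theta$ and ordinals
$$i_0<i_1<\dots<i_{k+1}<\xi_k<\dots<\xi_2<\xi_1<\xi_{k+1}<\xi_0<\lambda$$
such that $c(i_a,i_b,\xi_b,\xi_a)=n$ whenever $a<b$ and $\xi_b<\xi_a$.

The next proof uses elementary submodels as in [BHT]. The use of an auxiliary point outside the homogeneous set comes from the last step of [Sh761].

**1.5 Lemma.** *If $\lambda$ is regular and uncountable, $\theta<\lambda$, and $(*)_{\lambda,\theta}$ holds, then $(2^{<\lambda})^+\to(\lambda+k)^2_\theta$ for every $k<\omega$.*

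*Proof.* Put $\mu=2^{<\lambda}$, so $\mu^{<\lambda}=\mu$. Suppose that $k\ge1$ and that $F:[\mu^+]^2\to\theta$ has no homogeneous set of type $\lambda+k$.

Choose $N_i\prec H(\chi)$ for $i<\lambda$, each of size $\mu$ and closed under sequences of length $<\lambda$, with $\mu\cup\{\mu,F\}\subseteq N_i$ and with $N_i\in N_j$ for $i<j$. Put $\delta_i=N_i\cap\mu^+$, and fix $y^*<\mu^+$ above all the $\delta_i$.

Consider triples $t=(i,Z,n)$, where $Z\subseteq\mu^+\setminus\delta_i$ is an $n$-homogeneous set of size $k$. For $y\in\mu^+\setminus\delta_i$ let
$$Y_t(y)=\{x<\delta_i:F(x,z)=n\text{ for all }z\in Z\cup\{y\}\}.$$
Choose an inclusion-maximal $n$-homogeneous subset $s_t$ of $Y_t(y^*)$. As $s_t\cup Z$ is homogeneous, $|s_t|<\lambda$, so $s_t\in N_i$. Define
$$A_t=\{x\in\mu^+\setminus s_t:s_t\cup\{x\}\text{ is $n$-homogeneous}\},$$
$$B_t=\{y\in\mu^+\setminus\delta_i:s_t\text{ is a maximal $n$-homogeneous subset of }Y_t(y)\}.$$
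Both sets contain $y^*$. We have $A_t\in N_i$, and $B_t\in N_j$ whenever $j>i$ and $Z\subseteq\delta_j$. By maximality,
$$A_t\cap Y_t(y)=\emptyset\quad\text{for every }y\in B_t.\tag{1}$$

By recursion on $\xi<\lambda$ choose points $x_i^\xi<\delta_i$ for $i<\xi$. We require $x_i^\xi$ to belong to each of the following sets that is an element of $N_i$:

- $\mu^+\setminus\delta_{i'}$, for $i'<i$;
- $A_t$ and $B_t$, for $t=(i',Z,n)$ with $i'<\xi$ and $Z\subseteq\{x_j^\eta:j<\eta<\xi\}$.

There are fewer than $\lambda$ such sets, so their intersection is in $N_i$. It contains $y^*$, so by elementarity it meets $\delta_i$. Thus the choice is possible.

Apply $(*)_{\lambda,\theta}$ to $c(i,j,\eta,\xi)=F(x_i^\xi,x_j^\eta)$, and write $x_a=x_{i_a}^{\xi_a}$. The set $Z=\{x_1,\dots,x_k\}$ is $n$-homogeneous and lies in $\delta_{i_{k+1}}\setminus\delta_{i_0}$. Let $t=(i_0,Z,n)$. The points $x_{k+1}$ and $x_0$ were chosen after those of $Z$, so $x_{k+1}\in B_t$ and $x_0\in A_t$. But $F(x_0,x_b)=n$ for $1\le b\le k+1$. Hence $x_0\in Y_t(x_{k+1})$, contradicting (1). $\square_{1.5}$

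The next lemma is akin to the Erdős–Hajnal theorem on edge colourings of graphs without infinite cliques [EH67].

**1.6 Lemma.** *If $\theta$ is infinite and $\lambda>2^{2^\theta}$ is regular, then $(*)_{\lambda,\theta}$ holds.*

*Proof.* Fix $c$ and $k$, and put $\tau=2^\theta$. Take $M\prec H(\chi)$ of size $2^\tau$, closed under $\tau$-sequences, with $\tau^+\cup\{\tau^+,c,\lambda\}\subseteq M$. Fix $\xi^*<\lambda$ above $M\cap\lambda$, and let $W=(M\cap\lambda)\setminus\tau^+$. The sets $A\cap W$ with $\xi^*\in A\in M$ generate a proper $\tau^+$-complete filter on $W$.

For $j<\tau^+$ and a finite partial function $f$ from $j$ to $\theta$, put
$$P(j,f)=\{\eta\in W:c(i,j,\eta,\xi^*)=f(i)\text{ for all }i\in\operatorname{dom}f\}.$$
For fixed $j$ there are at most $\tau$ such sets. So we can choose $\eta_j\in W$ outside all those that are null for the filter.

Colour $i<j<\tau^+$ by $c(i,j,\eta_j,\xi^*)$. The Erdős–Rado theorem gives $i_0<\dots<i_{k+1}$ homogeneous in some colour $n$. By the choice of $\eta_{i_b}$, each set
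$$P_b=\{\eta\in W:c(i_a,i_b,\eta,\xi^*)=n\text{ for all }a<b\}$$
is positive.

Choose $\xi_a\in P_a$ in the order $a=k,\dots,1,k+1,0$. We require $\xi_a$ to exceed all earlier choices, and to satisfy $c(i_a,i_b,\xi_b,\xi_a)=n$ for each previously chosen $\xi_b$ with $b>a$. These requirements define a set in $M$. It contains $\xi^*$, because $\xi_b\in P_b$. It therefore meets $P_a$. $\square_{1.6}$

Lemmas 1.5 and 1.6 prove Theorem 1.1. $\square_{1.1}$

## §2

By Lemma 1.5, the following lemma proves Theorem 1.3. The good pairs in its first step are a variant of the frequent pairs of [HSZ].

**2.1 Lemma.** *Under the hypothesis of Theorem 1.3, $(*)_{\lambda,\omega}$ holds.*

*Proof.* Fix $c$ and $k$, and write $I^+$ for the family of positive sets. By countable completeness, there is a family $\mathcal D\subseteq I^+$, dense under inclusion, in which every decreasing $\omega$-sequence has positive intersection.

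Let $\mathcal E$ be the set of functions $E$ whose domain and values are positive sets. Put $E'\le E$ if $\operatorname{dom}E'\subseteq\operatorname{dom}E$ and $E'(j)\subseteq E(j)$ for all $j\in\operatorname{dom}E'$. Each of the orders $I^+\times I^+$, $I^+\times\mathcal E$ and $\mathcal E$ has the following property.

$(\dagger)$ If the sets $O_n$ $(n<\omega)$ are downward closed and have empty intersection, then below every element there is one that, for some $n$, has no extension in $O_n$.

Otherwise we could build a decreasing sequence, using only sets from $\mathcal D$, whose $n$-th term is in $O_n$. Its coordinatewise intersection would lie in every $O_n$. We apply $(\dagger)$ three times.

*Step 1.* For $i<j$, call $(A,B)\in I^+\times I^+$ *$(i,j,n)$-good* if for every positive $A'\subseteq A$, for almost all $\eta\in B$,
$$\{\xi\in A':j<\eta<\xi\text{ and }c(i,j,\eta,\xi)=n\}\in I^+.$$
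Every pair has a subpair that is $(i,j,n)$-good for some $n$. To see this, let $O_n$ consist of the pairs $(A,B)$ for which the displayed set, with $A'=A$, is null for every $\eta\in B$. The $O_n$ have empty intersection by countable completeness, and a pair with no extension in $O_n$ is good.

*Step 2.* Say that $j$ is *$(i,n)$-suitable* for $(A,E)$ if $i<j\in\operatorname{dom}E$ and $(A,E(j))$ has an $(i,j,n)$-good subpair. Call $(A,E)$ *$(i,n)$-rich* if each of its extensions has a suitable $j$. In that case almost every $j\in\operatorname{dom}E$ is suitable. By Step 1 and $(\dagger)$, for each $i$, every $(A,E)$ has an extension that is $(i,n)$-rich for some $n$.

*Step 3.* By Step 2 and $(\dagger)$, there are $n$ and $E^*$ such that for every $E\le E^*$ there are $i\in\operatorname{dom}E$ and an $(i,n)$-rich pair $(A,E')\le(E(i),E)$.

Goodness and richness pass to extensions. We construct, by induction on $m$, ordinals $i_0<\dots<i_{m-1}$, positive sets $A_0,\dots,A_{m-1}$ and $E\le E^*$ such that:

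- $(A_a,A_b)$ is $(i_a,i_b,n)$-good for $a<b<m$;
- $(A_a,E)$ is $(i_a,n)$-rich for $a<m$.

For the induction step, treat each $a<m$ in turn. Using richness, shrink $E$ so that every $j\in\operatorname{dom}E$ exceeds $i_a$ and has a set $A_a^j\subseteq A_a$ with $(A_a^j,E(j))$ being $(i_a,j,n)$-good. Step 3 then gives $i_m\in\operatorname{dom}E$ and an $(i_m,n)$-rich pair $(A_m,E')\le(E(i_m),E)$. Replace each $A_a$ by $A_a^{i_m}$, and $E$ by $E'$.

Stop at $m=k+2$. Choose $\xi_b\in A_b$ in the order $b=k,\dots,1,k+1,0$, above $i_{k+1}$ and above all earlier choices. By goodness, we can choose $\xi_b$ so that
$$\{\xi\in A_a:\xi>\xi_b\text{ and }c(i_a,i_b,\xi_b,\xi)=n\}$$
is positive for each $a<b$ not yet treated. Replace each such $A_a$ by this set and continue. The resulting ordinals witness $(*)_{\lambda,\omega}$. $\square_{2.1}$

## §3

From now on $\lambda=\lambda^{<\lambda}>\omega$. We add the counterexamples by approximations of size $<\lambda$, a method that goes back to Prikry [Pr].

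In both forcings, a condition $p$ is a structure on a nonempty set $a_p\in[\lambda^+]^{<\lambda}$, and it includes a colouring $F_p$ of $[a_p]^2$. There are at most $\lambda$ isomorphism types, and every order-isomorphic copy of a condition is a condition. If $q\le p$, then $a_p\subseteq a_q$ and $F_p\subseteq F_q$. In that situation we call the points of $a_p$ *old* and the other points of $a_q$ *new*.

We use the following game, starting from any $p_0$. In round $\varepsilon$, player I chooses $q_\varepsilon\le p_\varepsilon$, and II answers with $p_{\varepsilon+1}\le q_\varepsilon$. At a limit $\varepsilon$, II must supply a lower bound $p_\varepsilon$.

**3.1 Lemma.** *Suppose that such a forcing satisfies the following.*

(i) *Any two isomorphic conditions with domains $r\cup u$ and $r\cup v$, where $r<u<v$ and $u,v\ne\emptyset$, are compatible.*

(ii) *For every cardinal $\nu<\lambda$, II has a strategy for reaching $p_\nu$.*

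*Then the forcing has the preservation properties in Theorem 1.2. For a generic $G$, the set $A=\bigcup_{p\in G}a_p$ has order type $\lambda^+$, and each countable subset of $A$ lies in some $a_p$ with $p\in G$.*

*Proof.* The $\Delta$-system lemma and (i) give the $\lambda^+$-chain condition. By (ii), no sequence of ordinals of length $<\lambda$ is added. The forcing has size $\lambda^+$, so counting names shows that GCH is preserved. Applying (i) with $r=\emptyset$ shows that $A$ is unbounded in $\lambda^+$. For the last assertion, use (ii) to decide the elements of a countable subset one at a time and put them into the domain. $\square_{3.1}$

*Proof of Theorem 1.2(1).* A condition is a triple $p=(a,F,h)$, with $F:[a]^2\to\omega$ and $h:a\to\omega$, such that
$$\text{there is no $n$ and infinite $n$-homogeneous $Z\subseteq a$ with $h\le n$ on $Z$.}\tag{2}$$
The function $h$ tells us how to colour the edges from a new point below $a$. It is preserved only up to a bounded error, as with Todorčević's function $\rho_2$ [To].

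For $t<\omega$, write $q\le_t p$ if $q$ extends the domain and colouring of $p$, $|h_q-h_p|\le t$ on $a_p$, and every new $y$ has an old *parent* $y'$ such that:

(a) there is no infinite set $Z$ of old points above $y$ with $\{y\}\cup Z$ homogeneous;

(b) $h_p(y')<h_q(y)+t$;

(c) for old $x<y$, either $F_q(x,y)<h_q(y)+t$, or else $x<y'$ and $F_q(x,y)=F_p(x,y')$;

(d) for old $z>y$, $F_q(y,z)-h_p(z)<h_q(y)+t-h_p(y')$.

Put $q\le p$ if $q\le_t p$ for some $t$.

If $s\le_{t_1}q\le_{t_2}p$, then $s\le_{t_1+2t_2}p$. Indeed, points of $a_q\setminus a_p$ keep their parents. If $y\in a_s\setminus a_q$ has parent $y'\in a_q$, its parent $y''\in a_p$ is $y'$ when $y'\in a_p$, and is the parent of $y'$ otherwise. In both cases $h_p(y'')\le h_q(y')+t_2$. This gives (b) and (d), and (c) follows by applying (c) at most twice. So $\le$ and $\le_0$ are transitive.

**3.2 Claim.** *The forcing satisfies 3.1(i).*

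*Proof.* Let $p$ and $p'$ be the conditions on $r\cup u$ and $r\cup v$. Take their union, and put $F(x,z)=h(z)$ for $x\in u$ and $z\in v$. The result $q$ satisfies (2), since every infinite subset of its domain has infinite intersection with $a_p$ or with $a_{p'}$.

Let the parent of a point of $u$ or $v$ be its copy in the other set. Then $q\le_1p$ and $q\le_1p'$, as follows. Clause (b) is immediate. In (c), the second alternative holds for $x\in r$, and the first holds for $x\in u$, $y\in v$. Clauses (a) and (d) concern only $y\in u$, where $F(y,\cdot)=h$ on $v$. There (a) follows from (2) for $p'$, and (d) reads $0<1$. $\square_{3.2}$

**3.3 Claim.** *The union of a $\le_0$-decreasing sequence of limit length $<\lambda$ is a condition and a $\le_0$-lower bound.*

*Proof.* Only (2) needs proof. Suppose that $Z$ is $n$-homogeneous of type $\omega$, with $h\le n$ on $Z$. Each term of the sequence contains only finitely many points of $Z$. So there are terms with domains $a_0\subseteq a_1\subseteq\cdots$, and points $y_0<y_1<\cdots$ of $Z$, such that $y_m\in a_{m+1}\setminus a_m$. Fix parents in $a_l$ for the points of each $a_{l+1}\setminus a_l$.

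Define $y_{m,l}\in a_l$ by downward recursion, starting with $y_{m,m+1}=y_m$. Let $y_{m,l}=y_{m,l+1}$ if this point is in $a_l$, and let $y_{m,l}$ be its parent otherwise. By (b), $h$ drops at each change. So $h(y_{m,l})\le n$, and for fixed $m$ there are at most $n$ changes.

For $j<m$, downward induction on $l$ gives
$$y_j<y_{m,l}\quad\text{and}\quad F(y_j,y_{m,l})=n\qquad(j<l\le m+1).$$
Here we use (c), whose first alternative is excluded because $h(y_{m,l+1})\le n$.

Put $k_m=h(y_{m,m})\le n$. Choose $m$ such that $k_j=k_m$ for more than $n$ indices $j<m$. For one of these indices there is no change, so $z=y_{m,j+1}$ belongs to $a_j$. Clause (d) for $y_j$ gives
$$n-h(z)<h(y_j)-k_j\le n-k_j.$$
Hence $k_j<h(z)\le h(y_{m,m})=k_m$, a contradiction. $\square_{3.3}$

*Continuation of the proof of Theorem 1.2(1).* Given $q\le_t p$, obtain $q'$ from $q$ by using $h_p$ on the old points and $h_q+t$ on the new ones. Then $q'$ satisfies (2), because an infinite set has infinitely many old points or infinitely many new points. Moreover $q'\le_t q$ and $q'\le_0p$. Player II always answers in this way and takes unions at limits. By Claim 3.3, this proves 3.1(ii).

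Suppose that $X\cup Z$ is homogeneous for the generic colouring, where $X<Z$ have types $\lambda$ and $\omega$. Take $p\in G$ with $Z\subseteq a_p$. Then take $x\in X\setminus a_p$, and $q\le p$ in $G$ with $x\in a_q$. This contradicts (a). $\square_{1.2(1)}$

## §4

*Proof of Theorem 1.2(2).* Here $\theta$ is regular, and all domains have size at most $\theta^+$. We must now forbid monochromatic triangles formed by two old points and a new point below them. Each point $i$ of a condition will carry a recipe for colouring the edges from a point inserted just below $i$.

For words $\sigma,\sigma'\in\theta^{<\omega}$, put
$$D(\sigma,\sigma')=|\sigma|-|\sigma'|+\bigl|\{l<\min(|\sigma|,|\sigma'|):\sigma(l)\ne\sigma'(l)\}\bigr|.$$
On words of equal length, $D$ is the Hamming distance. Appending a letter to $\sigma$ increases $D(\sigma,\sigma')$ by at least $1$.

Say that two words are *$t$-close* if they differ in at most $t$ positions, counting positions where just one is defined. Replacing $\sigma$ by a $t$-close word changes $D(\sigma,\sigma')$ by at most $2t$.

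The set of colours is $\theta\times\theta^{<\omega}\times\omega^{<\omega}$, which has size $\theta$. A condition consists of a domain $a$, a colouring $F$, a function $h:a\to\omega$, and, for all $i\le z$ in $a$:

- an ordinal $\beta(i,z)<\theta$;
- words $w_\alpha(i,z)\in\theta^{h(z)}$, for $\alpha<\theta$;
- a nonempty sequence $g(i,z)\in\omega^{<\omega}$.

These must satisfy two requirements.

(A) If $i\le y<z$, the colour $F(y,z)$ has first two coordinates $\alpha,\sigma$, and $\alpha\ge\beta(i,y),\beta(i,z)$, then for some $l$ in the domains of both $g(i,y)$ and $g(i,z)$,
$$D(w_\alpha(i,z),\sigma)>g(i,z)_l-g(i,y)_l.$$

(B) For all $i<j$ there is $\gamma<\theta$ such that, whenever $z\ge j$ and $\alpha\ge\gamma,\beta(i,z),\beta(j,z)$,
$$D(w_\alpha(i,z),w_\alpha(j,z))\ge g(i,z)_0.$$

Both are vacuous on a one-point domain. The recipe at $i$ is the colour
$$R(i,z)=\bigl(\beta(i,z),\ w_{\beta(i,z)}(i,z),\ g(i,z)\bigr).$$
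By (A),
$$\text{there are no $i\le y<z$ with }R(i,y)=R(i,z)=F(y,z).\tag{3}$$

Put $q\le p$ if $q$ extends the domain and colouring of $p$ and the following hold.

(C) There is no homogeneous triple $x<y<z$ with $x$ new and $y,z$ old.

(D) There is $t<\omega$, and for each $x\in a_q$ there are $\kappa_x<\theta$ and $n_x<\omega$, with $n_x=0$ exactly when $x$ is old, such that for every old $z\ge x$, writing $x^*=\min(a_p\setminus x)$:

- $\max(\beta_q(x,z),\kappa_x)=\max(\beta_p(x^*,z),\kappa_x)$;
- $w^q_\alpha(x,z)$ and $w^p_\alpha(x^*,z)$ are $t$-close, for every $\alpha$;
- $g_q(x,z)$ has the same length as $0^{n_x}{}^\frown g_p(x^*,z)$, and differs from it by at most $t$ in each entry.

Write $q\le^*p$ if we can take $t=0$ and all $\kappa_x=0$. In that case $q$ extends all the data of $p$. Both relations are transitive: add the numbers $t$, add the corresponding numbers $n_x$, and take maxima of the corresponding $\kappa_x$.

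We shall use the following operation. Assign pairwise eventually different functions $e_x:\theta\to\theta$ to the points of the domain. This is possible because there are $\theta^+$ such functions. To *raise $z$ by $(T,T')$* means to add $T$ to $h(z)$ and, for all $x\le z$, to append $T$ copies of $e_x(\alpha)$ to each $w_\alpha(x,z)$ and add $T'$ to every entry of $g(x,z)$.

Raising $z$ increases the left side of (A) by at least $T$. It increases the left side of (B) by $T$ whenever $e_i(\alpha)\ne e_j(\alpha)$.

**4.1 Claim.** *The forcing satisfies 3.1(i).*

*Proof.* Let $p$ and $p'$ be the conditions on $r\cup u$ and $r\cup v$, and put $\delta=\min v$. For $i\in r$, let $\gamma_i$ witness (B) for the pair $i,\delta$ in $p'$. Form $q$ from the union of $p$ and $p'$ as follows.

- For $x\in u$ and $z\in v$, put
$$F(x,z)=R_{p'}(\delta,z),\quad\beta(x,z)=\beta_{p'}(\delta,z),$$
$$w_\alpha(x,z)=w^{p'}_\alpha(\delta,z),\quad g(x,z)=\langle0\rangle^\frown g_{p'}(\delta,z).$$
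- Raise each $z\in u$ by $(1,1)$. For $i\in r$ and $z\in u$, replace $\beta(i,z)$ by $\max(\beta_p(i,z),\gamma_i)$.

We check (A). If $y,z\in r\cup u$, it follows from (A) in $p$, since raising either point by $(1,1)$ preserves the inequality. If $y,z\in r\cup v$, it follows from (A) in $p'$; for $i\in u$ we use $\delta$ in place of $i$ and shift $l$ by one.

There remains the case $y\in u$, $z\in v$. Then $\alpha=\beta(\delta,z)$, $\sigma=w_\alpha(\delta,z)$ and $g(i,y)_0\ge1$. It suffices to show that
$$D(w_\alpha(i,z),\sigma)\ge g(i,z)_0.$$
For $i\in u$, both sides are zero. For $i\in r$, this is (B) for $i,\delta$, since $\alpha\ge\beta(i,y)\ge\gamma_i$.

We check (B) separately for $z$ in $r$, $u$ and $v$, and take the largest of the three witnesses. For $z\in r\cup u$, use (B) in $p$ and take $\gamma$ beyond the agreements of $e_i$ and $e_j$. For $z\in v$, the case $i\in u$ is trivial because $g(i,z)_0=0$. The case $i\in r$, $j\in u$ follows from (B) for $i,\delta$. The other cases lie within $p'$.

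Thus $q$ is a condition. We have $q\le^*p'$, where (C) follows from (3). We also have $q\le p$, with $t=1$ and $\kappa_i=\gamma_i$ for $i\in r$. Here (C) is vacuous. $\square_{4.1}$

**4.2 Claim.** *Let $q\le p$. There is $m:[a_q]^2\to\theta$ such that for every $\rho:a_q\to\theta$ there is a condition $q'$ with domain $a_q$ satisfying:*

(a) *$q'\le q$ and $q'\le^*p$;*

(b) *if $i<j$ and $m(i,j)\le\max(\rho(i),\rho(j))$, then in $q'$ the value $\gamma=0$ witnesses (B) for $i,j$ and all new $z$.*

*Proof.* Fix $t,\kappa_x,n_x$ as in (D), and fix the functions $e_x$. Let $m(i,j)$ witness (B) in $q$ and lie beyond all agreements of $e_i$ and $e_j$. Given $\rho$, keep the colouring of $q$ and change the other data as follows.

For old $z$, put $h'(z)=h_p(z)$ and, for all $x\le z$,
$$\beta'(x,z)=\beta_p(x^*,z),\quad w'_\alpha(x,z)=w^p_\alpha(x^*,z),\quad g'(x,z)=0^{n_x}{}^\frown g_p(x^*,z).$$
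For new $z$, raise $z$ by $(4t,3t)$ and put
$$\beta'(x,z)=\max(\beta_q(x,z),\kappa_x,\rho(x)).$$

We check (A). If $y$ and $z$ are both old, use (A) in $p$ at $i^*$, shifting $l$ by $n_i$. Otherwise the hypothesis on $\alpha$ gives $\alpha\ge\kappa_i$, and hence $\alpha\ge\beta_q(i,y),\beta_q(i,z)$ by (D). So (A) in $q$ gives an $l$ for which
$$D(w^q_\alpha(i,z),\sigma)-g_q(i,z)_l+g_q(i,y)_l>0.$$
On passing to $q'$, the first two terms together increase by at least $t$ if $z$ is new, and decrease by at most $3t$ if $z$ is old. The last term increases by $3t$ if $y$ is new, and decreases by at most $t$ if $y$ is old. At least one of $y,z$ is new, so the expression remains positive.

We check (B). Suppose first that $z$ is old. If $i$ is new, then $g'(i,z)_0=0$ and there is nothing to prove. If $i$ is old, use (B) in $p$ for $i,j^*$. Now suppose that $z$ is new and $\alpha\ge m(i,j)$. Then the left side of (B) has increased by $4t$ and the right side by $3t$.

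So $q'$ is a condition. Clause (b) holds because $\beta'(x,z)\ge\rho(x)$ for new $z$. The definition gives $q'\le^*p$. It also gives $q'\le q$, with error bound $4t$ and with the ordinals $\max(\kappa_x,\rho(x))$ in (D). $\square_{4.2}$

To preserve (B) at limit stages, we use a form of the Sierpiński–Kuratowski decomposition [Ku].

**4.3 Claim.** *There are sets $S(\xi,\varepsilon)\in[\theta^+]^{<\theta}$, for $\xi,\varepsilon<\theta^+$, such that whenever $\eta\ne\xi$, all but fewer than $\theta$ ordinals $\varepsilon$ satisfy $\eta\in S(\xi,\varepsilon)$ or $\xi\in S(\eta,\varepsilon)$.*

*Proof.* Fix injections $f_\nu:\nu+1\to\theta$ for $\nu<\theta^+$. With $\nu=\max(\xi,\varepsilon)$, put
$$S(\xi,\varepsilon)=\{\eta\le\nu:f_\nu(\eta)\le\max(f_\nu(\xi),f_\nu(\varepsilon))\}.$$
Let $\eta<\xi$. If $\varepsilon\ge\xi$, one of the two alternatives holds, by comparing $f_\varepsilon(\eta)$ with $f_\varepsilon(\xi)$. If $\varepsilon<\xi$, the first holds unless $f_\xi(\varepsilon)<f_\xi(\eta)$. This excludes fewer than $\theta$ values of $\varepsilon$. $\square_{4.3}$

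*Continuation of the proof of Theorem 1.2(2).* We verify 3.1(ii). There are at most $\theta^+$ rounds. As points appear, II gives them distinct labels $\ell(x)<\theta^+$, using a separate block of $\theta^+$ labels in each round.

In round $\varepsilon$, II applies Claim 4.2 to $q_\varepsilon\le p_\varepsilon$, obtains $m$, and puts
$$\rho(x)=\sup\bigl\{m(\{x,y\}):y\in a_{q_\varepsilon}\setminus\{x\},\ \ell(y)\in S(\ell(x),\varepsilon)\bigr\}.$$
This is below $\theta$ by regularity. The resulting $q'$ is $p_{\varepsilon+1}$. At limits II takes unions.

We show that each such union is a condition. Its domain has size $<\lambda$, and (A) is inherited because it concerns three points at a time. For (B), fix $i<j$ in the domain of an earlier $p_{\varepsilon_0}$. One witness works for all $z$ in that domain. Each subsequent round has a witness for the points $z$ that first appear in it. By Claims 4.2(b) and 4.3, this witness can be taken to be $0$ in all but fewer than $\theta$ rounds. The supremum of these witnesses is below $\theta$, so (B) holds.

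The union is $\le^*$ every earlier $p_\varepsilon$. Indeed, with $t=0$ and $\kappa_x=0$, the clauses (C) and (D) concern one new point at a time. This proves 3.1(ii).

Finally, suppose that $X\cup\{y,z\}$ is homogeneous for the generic colouring, where $X<\{y,z\}$ and $X$ has type $\lambda$. Take $p\in G$ with $y,z\in a_p$. Then take $x\in X\setminus a_p$, and $q\le p$ in $G$ with $x\in a_q$. This contradicts (C). $\square_{1.2(2)}$

*Proof of Corollary 1.4.* Under GCH we have $2^{2^\theta}=\theta^{++}$, and $2^{<\lambda}=\lambda^{<\lambda}=\lambda$ for regular $\lambda$. So part (1) and the first sentence of part (2) follow from Theorems 1.1 and 1.2.

For the last assertion, start with GCH and a measurable cardinal $\kappa$, and force with the Levy collapse $\mathrm{Col}(\omega_1,{<}\kappa)$. This preserves GCH. By the theorem of Galvin, Jech and Magidor [GJM], also due to Laver, the extension has a proper $\omega_2$-complete ideal $I$ on $\kappa=\omega_2$, containing all singletons, such that $\mathcal P(\omega_2)/I$ has a $\sigma$-closed dense subset. Apply Theorem 1.3. $\square_{1.4}$
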